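\documentclass[a4paper]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\numberwithin{equation}{section}

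\begin{document}
\title[Cocompact automorphism groups and CR geometries]{Hyperbolic manifolds with cocompact automorphism groups and 2--nondegenerate CR geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32M05, 32Q45, 32M15, 32V40}

\begin{abstract}
This article determines the structure of the Kobayashi hyperbolic manifolds, and in particular of the bounded domains, whose automorphism group acts cocompactly. We show that either the group is discrete, or the manifold is a Siegel domain of the third kind over a smaller manifold of the same class, and we characterize the Siegel domains that occur. Their edges are model CR geometries, which are 2--nondegenerate exactly where a period map is an immersion. We assume no boundary regularity, no K\"ahler metric, no transitivity and no lattice. We also show that a unimodular automorphism group forces a splitting into a bounded symmetric domain and a manifold with discrete automorphism group.
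\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The most symmetric models in CR geometry often come from domains with large automorphism groups. The sphere bounds the ball, and the Levi--degenerate boundary orbits of the bounded symmetric domains \cite{KZ06} supply basic examples of the 2--nondegenerate CR geometries with simple models, whose equivalence problem and fundamental invariants were treated by Gregorovi\v c \cite{Gr19,Gr20}. A symmetric domain can be realized along such an orbit as a \emph{Siegel domain of the third kind}, i.e., as a holomorphic family of quadratic domains parametrized by a leaf of the Levi kernel \cite{PS69,WK65}. Once simplicity is dropped, there are many more models. Gregorovi\v c, Kol\'a\v r and Sykes \cite{GKS} showed that the hypersurface models depend on an arbitrary holomorphic immersion into the space of symmetric matrices. This leads to the global side of the equivalence problem: which complex manifolds have a large automorphism group, and are they all built from such models?

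We take ``large'' to mean that $\Aut(X)$ acts \emph{cocompactly} on the Kobayashi hyperbolic manifold $X$. Two extreme cases are classical. If the action is \emph{transitive}, then $X$ is a Siegel domain, by Vinberg, Gindikin and Piatetski-Shapiro \cite{VGP} for bounded domains and by Nakajima \cite{Nk85} in general. If a \emph{discrete} subgroup is cocompact, then one expects symmetric domains. This was proved for generalized Siegel domains by Vey \cite{Ve70}, for convex domains by Frankel \cite{Fr89}, and recently for semialgebraic domains in \cite{OAI}. Smoothly bounded domains give only the ball \cite{Wo77,Ro79,Zi}. Nadel \cite{Na90} and Frankel \cite{Fr95} proved that the universal cover of a compact manifold with ample canonical bundle splits into a symmetric domain and a factor with discrete automorphism group.

Cocompact actions are more varied than these two cases suggest. For example, the tube over a nonhomogeneous divisible convex cone \cite{Be04} has a cocompact automorphism group. We know of no earlier structure theorem for the whole class. In this article we prove the following for every connected hyperbolic manifold $X$ with cocompact automorphism group:

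\begin{enumerate}
\item The group $\Aut(X)$ is nondiscrete if and only if
$$X\cong\{(b,z,w)\in B\times\C^r\times\C^m:\ \Im w-Q_b(z)\in C\}$$
for a \emph{cocompact Siegel datum}, see Definition \ref{datum} and Theorem \ref{main}. Here $m\geq1$, $C$ is a convex cone, the quadratic forms $Q_b$ are given by a holomorphic period map, and $B$ is again hyperbolic with cocompact automorphism group.
\item Consequently, $X$ is an iterated Siegel domain over a manifold whose automorphism group is discrete and cocompact, see Corollary \ref{tower}.
\item If $\Aut(X)$ is unimodular, for instance if it contains a cocompact discrete subgroup, then $X$ is the product of a bounded symmetric domain and a manifold with discrete automorphism group, see Theorem \ref{split}. This gives the Nadel--Frankel splitting for hyperbolic manifolds, without a K\"ahler structure and without a free action.
\item For $r\geq 1$, the edge $\Im w=Q_b(z)$ is 2--nondegenerate exactly where the period map is an immersion, see Proposition \ref{edge}. If this happens somewhere and $\Aut(X)$ is unimodular, then $X$ is symmetric, see Corollary \ref{simple}. Without unimodularity, nonhomogeneous examples appear already in $\C^3$. We list all cases of dimension two and three in the Appendix.
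\end{enumerate}

These results reduce the classification to manifolds with discrete cocompact groups, to convex cones with cocompact groups, and to equivariant period maps. We do not classify those three ingredients.

As in \cite{VGP}, the proof starts from an abelian ideal of vector fields. Without transitivity there is no $j$--algebra to work with, and we study the complex flow of the ideal instead. Its exit times are plurisuperharmonic, as observed for Stein manifolds by Forstneri\v c \cite{Fo96}, and we show that this forces all complex orbits to have the same asymptotic cone. Pushing $X$ to infinity inside this cone yields a retraction, in the spirit of Bedford \cite{Be83}. Comparing distant scales then produces a nilpotent group acting along the fibres. Kourganoff \cite{Ko19} used contractions for a similar purpose in the study of similarity structures. The gradings in Section \ref{KapUni} go back to \cite{KMO,Ve70}. None of the classification theorems quoted above is used in the proofs of (1)--(3).

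\section{Hyperbolic manifolds and cocompact groups}\label{KapHyp}

This section fixes the notation and collects standard facts, for which we refer to \cite{Ko98}.

Let $X$ be a connected complex manifold that is \emph{hyperbolic}, i.e., whose Kobayashi pseudodistance $d$ is a distance. Every bounded domain is hyperbolic. Holomorphic maps do not increase the Kobayashi distance or the Kobayashi--Royden metric, so $X$ contains no entire curve. The group $G=\Aut(X)$ is a second countable Lie group acting properly. Its Lie algebra $\fg$ consists of the holomorphic vector fields with complete real flow. We use the bracket of vector fields and write $\Ad(h)Y=h_*Y$.

A closed subgroup $H\subset G$ is \emph{cocompact} if $X=HK$ for a compact set $K$. When such a subgroup exists, closed balls in $X$ are compact and the following tools are available:

\begin{enumerate}
\item A sequence of holomorphic maps from a connected manifold to $X$ has a locally uniformly convergent subsequence, provided that it is bounded along one convergent sequence of points.
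\item There is a $G$--invariant Hermitian metric $|\cdot|$. It is complete and uniformly equivalent to the Kobayashi--Royden metric, and we write $\dist$ for its distance. A holomorphic vector field of bounded length has a complete complex flow and therefore vanishes.
\item An estimate between continuous $H$--equivariant quantities has to be checked only on compact sets. For instance, two equivariant families of norms on a finite--dimensional $H$--module are uniformly equivalent, and such a family changes by a bounded factor over bounded distances. We refer to this as \emph{uniformity}.
\item The image of a holomorphic retraction of $X$ is a closed connected complex submanifold \cite{Ro63}, and its Kobayashi distance is the restriction of $d$.
\end{enumerate}

We denote the unit disc by $\Delta$, and $\asymp$ means equality up to bounded factors.

\section{Siegel domains and 2--nondegenerate CR geometries}\label{KapSiegel}

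In this section we describe the models, which are those of \cite{PS69} with an arbitrary base.

\begin{defn}\label{datum}
A \emph{Siegel datum} consists of:
\begin{enumerate}
\item a connected hyperbolic manifold $B$, possibly a point,
\item a nonempty open convex cone $C\subset\R^m$, $m\geq1$, whose closure contains no line,
\item a Hermitian map $F:\C^r\times\C^r\to\C^m$, $r\geq0$, linear in the first argument, with $F(z,z)\in\bar C\setminus\{0\}$ for $z\neq0$,
\item a \emph{period map}, i.e., antilinear maps $t_b$ of $\C^r$ depending holomorphically on $b\in B$, such that
$$F(t_bz,z')=F(t_bz',z),\qquad F(z,z)-F(t_bz,t_bz)\in\bar C\setminus\{0\}\ \text{ for }z\neq0.$$
\end{enumerate}
We put $J_b=(1+t_b)^{-1}i(1+t_b)$ and $Q_b(z)=\Re F(z,(1+t_b)^{-1}z)$. The \emph{Siegel domain} of the datum is
$$\cS=\{(b,z,w)\in B\times\C^r\times\C^m:\ \Im w-Q_b(z)\in C\}.$$
A \emph{symmetry} of the datum is a triple $(\beta,g,l)$, where $\beta\in\Aut(B)$, $g$ is a linear automorphism of $C$, and $l\in GL_\R(\C^r)$ satisfies
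$$\Im F(lz,lz')=g\Im F(z,z'),\qquad lJ_b=J_{\beta(b)}l.$$
The datum is \emph{cocompact} if its symmetries act cocompactly on $B\times C$.
\end{defn}

Let $\cN_F$ be $\R^m\times\C^r$ with the product $(a,p)(a',p')=(a+a'+2\Im F(p,p'),p+p')$. The symmetry of $F(t_b\,\cdot,\cdot)$ shows that
$$(a,p)\cdot(b,z,w)=\bigl(b,\ z+p+t_bp,\ w+a+2iF(z,p)+iF(p+t_bp,p)\bigr)$$
is a holomorphic action that preserves $\Im w-Q_b(z)$. The vector fields corresponding to $p,p'\in\C^r$ have the bracket
\begin{equation}\label{modelbr}
[p,p']=-4\Im F(p,p').
\end{equation}
The map $(n,b,y)\mapsto n\cdot(b,0,iy)$ is a diffeomorphism $\cN_F\times B\times C\to\cS$. At $(b,0,iy)$, the tangent space is the direct sum of the tangent space of $\{z=0\}$ and of $(\C^r,J_b)$.

\begin{lem}\label{converse}
The domain $\cS$ is biholomorphic to a domain in the product of $B$ with a bounded domain, and hence is hyperbolic. If the datum is cocompact, then $\Aut(\cS)$ is cocompact and nondiscrete.
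\end{lem}
\begin{proof}
For $z=p+t_bp$ we have
$$2Q_b(z)-F(z,z)=F(p,p)-F(t_bp,t_bp)\in\bar C.$$
Thus $\cS\subset B\times\{\Im w-\frac12F(z,z)\in C\}$. The second factor is a Siegel domain of the second kind, which is biholomorphic to a bounded domain \cite{PS69}.

A symmetry defines the diffeomorphism $(a,p)\cdot(b,0,iy)\mapsto(ga,lp)\cdot(\beta b,0,igy)$. It normalizes $\cN_F$ and its differential is complex linear at the points $(b,0,iy)$, so it is holomorphic. These maps and $\cN_F$ generate a group that acts cocompactly.
\end{proof}

The \emph{edge} of $\cS$ is the CR submanifold $M=\{\Im w=Q_b(z)\}$ of codimension $m$. Recall from \cite{Gr19,Gr20} that the \emph{second--order Levi--Tanaka algebra} of a CR geometry $(M,\mathcal D,\mathcal I)$ with Levi kernel $\mathcal K$ consists of the graded algebra generated by $\mathcal D/\mathcal K$, its complex structure, and the space of antilinear parts of the maps $[\mathcal K,\cdot\,]$ on $\mathcal D/\mathcal K$. The geometry is \emph{2--nondegenerate} if $\mathcal K$ injects into this space.

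\begin{prop}\label{edge}
Suppose $r\geq1$ and the values $F(z,z)$ span $\R^m$. Then the leaves of the Levi kernel of $M$ are the translates of $B\times\{0\}$ by $\cN_F$, and the second--order Levi--Tanaka algebra over $b$ is
$$(\R^m\oplus\C^r,\ J_b,\ dJ(T_bB)).$$
In particular, $M$ is 2--nondegenerate exactly where $b\mapsto t_b$ is an immersion.
\end{prop}
\begin{proof}
The group action identifies $M$ with $\cN_F\times B$. Then $\mathcal D$ is the sum of $TB$ and the left--invariant distribution $\C^r$, on which $\mathcal I=J_b$. A vector field $U$ on $B$ commutes with each left--invariant field $p$, and $\Im F$ is nondegenerate. So $\mathcal K=TB$. Finally, $[U,\mathcal Ip]-\mathcal I[U,p]=dJ(U)p$.
\end{proof}

For $m=1$ and an immersive period map, these edges are the pseudoconvex models of \cite{GKS}.

\section{Complex flows and the invariant cone}\label{KapCone}

In this section we construct the cone $C$. From now on, $H\subset G$ is a closed cocompact subgroup with Lie algebra $\fh$, and $X=HK$.

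Let $\fa\subset\fg$ be an abelian subalgebra. For $w\in\fa_\C$, we denote by $T_w$ the time--one map of the vector field $w$ and put
$$D_x=\{u\in\fa:\ T_{iu}x\text{ is defined}\}.$$
The set $\{(x,u):u\in D_x\}$ is open, and each $D_x$ is star--shaped about $0$. Since the fields in $\fa$ are complete and commute, $T_wx$ is defined precisely for $\Im w\in D_x$ and is holomorphic in $(x,w)$. We call the set of these points $T_wx$ the \emph{tube} through $x$.

\begin{lem}\label{disc}
Let $f$ be a holomorphic map from a neighborhood of $\bar\Delta$ to $X$, and let $u:\bar\Delta\to\fa$ be continuous and harmonic in $\Delta$. If $u(\zeta)\in D_{f(\zeta)}$ for $|\zeta|=1$, then the same holds on $\bar\Delta$. Moreover, every $D_x$ is convex and $D_{T_wx}=D_x-\Im w$.
\end{lem}
\begin{proof}
After a small perturbation that keeps the value of $u$ at a given point, we may assume $u=\Im\varphi$ for a polynomial $\varphi$. The hypothesis persists on a closed annulus $1-\delta\leq|\zeta|\leq1$, where the points $f_s(\zeta)=T_{s\varphi(\zeta)}f(\zeta)$, $0\leq s\leq1$, stay in a compact set. Whenever $f_s$ is defined on all of $\bar\Delta$, it does not increase distances, so its image lies in a compact set independent of $s$. Hence the set of these $s$ is open and closed in $[0,1]$, and it contains $1$.

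Let $u_0,u_1\in D_x$ and $0<\lambda<1$, and choose $\eta>0$ with $(1+\eta)u_j\in D_x$. Take continuous functions $\chi_0,\chi_1:\partial\Delta\to[0,1+\eta]$ with disjoint supports and with means $1-\lambda$ and $\lambda$. The first claim for $f\equiv x$ and the boundary values $\chi_0u_0+\chi_1u_1$ gives $(1-\lambda)u_0+\lambda u_1\in D_x$.

Segments in $\fa+iD_x$ are mapped to trajectories, so $D_x-\Im w\subset D_{T_wx}$. Exchanging the two points gives equality.
\end{proof}

\begin{lem}\label{free}
Every connected nilpotent subgroup of $G$ normalized by $H$ is closed, is simply connected, and acts freely on $X$.
\end{lem}
\begin{proof}
The closure of the subgroup has a unique maximal compact subgroup, which is a torus normalized by $H$. It suffices to show that this torus is trivial, because the action is proper and connected subgroups of simply connected nilpotent groups are closed and simply connected.

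Suppose that its Lie algebra $\fa$ is nonzero, and choose $x$ with trivial isotropy in the torus. Then $D_x$ contains no line, since a line would give an entire curve. The group $H$ preserves the integral lattice of $\fa$ and thus a volume on $\fa$. All $D_{x'}$ with $x'\in K$ contain a common ball about $0$, so every $D_{x'}$, $x'\in X$, contains a set of a fixed positive volume that is symmetric about $0$. By Lemma \ref{disc}, every point of $D_x$ is the center of such a set inside $D_x$.

Choose a linear form $\xi$ with bounded sublevel sets on $D_x$, and let $\xi_0=\inf_{D_x}\xi$. A symmetric subset of $D_x$ with center in $\{\xi<\xi_0+\ep\}$ lies in $D_x\cap\{\xi<\xi_0+2\ep\}$. The volume of the latter set tends to $0$ with $\ep$, a contradiction.
\end{proof}

We now fix a nonzero abelian subalgebra $\fa\subset\fh$ that is \emph{invariant and irreducible} under $H$, and put $m=\dim\fa$ and $\rho(h)=\Ad(h)|_\fa$. Then
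$$hT_w=T_{\rho(h)w}h,\qquad D_{hx}=\rho(h)D_x.$$
By Lemma \ref{free}, $\|u\|_x=|u(x)|$ is an equivariant family of norms on $\fa$, and no $D_x$ contains a line. There is a constant $c$ such that
\begin{equation}\label{compare}
\{\|u\|_x<c^{-1}\}\subset D_x\cap(-D_x)\subset\{\|u\|_x\leq c\}.
\end{equation}
The first inclusion follows from uniformity. The second follows because $\pm u\in D_x$ gives a holomorphic map of the strip $|\Im\zeta|<1$ into $X$ with derivative $u(x)$ at $0$.

\begin{prop}\label{cone}
The recession cone $\{u:\R_+u\subset D_x\}$ is independent of $x$. It contains no line and is the closure of a nonempty $H$--invariant open convex cone $C$.
\end{prop}
\begin{proof}
For $u\in\fa$, let $\ell(x)=\sup\{s:su\in D_x\}$ be the exit time. Suppose $\ell(x)=\infty$ and put $x^s=T_{isu}x$. For some $\delta>0$ we have $\pm(s+\delta)u\in D_{x^s}$, so \eqref{compare} gives $\|u\|_{x^s}=O(1/(1+s))$. By uniformity, the covariant derivative of $u$ on the unit ball about $x^s$ is at most $c'/(1+s)$. By Gronwall's inequality, the trajectory of $iu$ through $x'$ stays within $(1+s)^{c'}\dist(x,x')$ of $x^s$ as long as this number is less than $1$. Hence
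\begin{equation}\label{pole}
\ell(x')\geq\dist(x,x')^{-1/c'}-1.
\end{equation}
Let $f:\Delta\to X$ be holomorphic with $f(0)=x$. The function $\ell\circ f$ is positive and lower semicontinuous, and it satisfies the super--mean--value inequality by Lemma \ref{disc}. The minimum principle on the annulus $\ep<|\zeta|<1$ gives
$$\ell(f(\zeta))\geq\frac{\log|\zeta|}{\log\ep}\,\min_{|\zeta'|=\ep}\ell(f(\zeta')).$$
By \eqref{pole} the right side tends to infinity as $\ep\to0$, so $\ell\circ f\equiv\infty$. Any two points are joined by a chain of discs. Thus the recession cone is independent of $x$, and so it is $H$--invariant.

To see that it is nonzero, take $x$ and $u$ with $\ell=\ell(x)<\infty$, and let $s_j\uparrow\ell$. Put $x_j=T_{is_ju}x$ and $u_j=(s_j-\ell)u$. Then $D_{x_j}$ contains $su_j$ for $-1<s\leq s_j/(\ell-s_j)$, but does not contain $-u_j$. So $\|u_j\|_{x_j}\asymp1$ by \eqref{compare}. After moving the pairs $(x_j,u_j)$ by elements of $H$, we may assume that they converge to $(x',u')$ with $u'\neq0$. A subsequence of the maps $\zeta\mapsto T_{\zeta u_j}x_j$ converges to a complex trajectory of $u'$ defined on $\Im\zeta>-1$. Hence $u'$ lies in the recession cone, which spans $\fa$ by irreducibility.
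\end{proof}

It follows that $T_w$ is a holomorphic self--map of $X$ for every $w\in\fa+i\bar C$. We fix a norm $\|\cdot\|$ on $\fa$, a vector $v\in C$, and a linear form $\xi$ that is positive on $\bar C\setminus\{0\}$. For $x\in X$, choose a point $u_x\in\bar D_x$ minimizing $\xi$. Since $u_x+C\subset D_x$, we can define the \emph{ray}
$$x_s=T_{i(u_x+sv)}x,\qquad s>0.$$

\begin{lem}\label{ray}
We have $\|u\|_{x_s}\asymp\|u\|/s$, with constants independent of $x$ and $s$.
\end{lem}
\begin{proof}
We have $C-sv\subset D_{x_s}\subset\{\xi>-s\xi(v)\}$. By \eqref{compare}, the first inclusion gives the upper bound, and the second gives the lower bound for $u\in\bar C$. By uniformity, every $u$ can be written as $u_1-u_2$ with $u_j\in\bar C$ and $\|u_j\|_{x_s}\leq c''\|u\|_{x_s}$. This gives the lower bound in general.
\end{proof}

\section{The underlying base and the nilpotent group}\label{KapBase}

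In this section we construct the base $B$ and the group that will become $\cN_F$. Put $\cT=\fa+iC$.

Fix a point $o$ and choose $h_j\in H$, $j\in\mathbb N$, with $h_jo_j\in K$. By Lemma \ref{ray}, the maps $g_j=j\rho(h_j)$ and their inverses are bounded. Along a subsequence, $h_jo_j$ converges and $g_j\to g\in\Aut(C)$. The map $(w,x)\mapsto T_wh_jx$ sends $(i(j-1)\rho(h_j)v,o_1)$ to $h_jo_j$, and these arguments converge to $(igv,o_1)\in\cT\times X$. So, along a further subsequence, there is a limit
$$R_w=\lim T_wh_j:X\to X,\qquad w\in\cT,$$
which is holomorphic in $(w,x)$. Since $\rho(h_j)\to0$, we have
\begin{equation}\label{RT}
T_{w'}R_w=R_{w+w'},\qquad R_wT_{w'}=R_w\qquad\text{for }w'\in\fa+i\bar C.
\end{equation}
Define the $H$--invariant function
$$d_\infty(x,x')=\inf_{u\in C}d(T_{iu}x,T_{iu}x').$$
The infimum is the limit along any sequence in $C$ that eventually exceeds each element in the order defined by $C$. Since $T_wh_j=h_jT_{jg_j^{-1}w}$, it follows that
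\begin{equation}\label{dinf}
d(R_wx,R_wx')=d_\infty(x,x').
\end{equation}
Thus $d_\infty$ is a pseudodistance, $d_\infty\leq d$, and $d_\infty(T_{w'}x,x)=0$ by \eqref{RT}.

\begin{prop}\label{base}
There are a holomorphic retraction $\pi:X\to B\subset X$ and a holomorphic map $\iota:B\times\cT\to X$ with the following properties:
\begin{enumerate}
\item $\pi(x)=\pi(x')$ if and only if $d_\infty(x,x')=0$. In particular, $\pi$ is constant on tubes and $H$ acts holomorphically on $B$.
\item $\pi(\iota(b,w))=b$, $d(\iota(b,w),\iota(b',w))=d(b,b')$, and $\iota(B,w)=\overline{R_w(X)}$.
\item The tube through $\iota(b,w)$ is $\iota(b,\cT)$. More precisely, $D_{\iota(b,w)}=C-\Im w$ and $T_{w'}\iota(b,w)=\iota(b,w+w')$.
\end{enumerate}
\end{prop}
\begin{proof}
For $w,w'\in\cT$, equation \eqref{dinf} gives
$$d(R_wh_j^{-1}R_{w'}x,R_wx)=d_\infty(R_{w'}x,h_jx)\leq d(R_{w'}x,T_{w'}h_jx)\to0.$$
So a subsequence of $R_wh_j^{-1}$ converges, jointly in $(w,x)$, to a holomorphic map $P_w$ with $P_wR_{w'}=R_w$. Consequently $P_wP_{w'}=P_w$, and $P_w$ is a retraction onto $\overline{R_w(X)}$. By \eqref{dinf}, $d(P_wx,P_wx')=d_\infty(x,x')$. Put $\pi=P_{iv}$, $B=\pi(X)$ and $\iota(b,w)=P_w(b)$. This proves (1) and (2).

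By \eqref{RT}, $\iota(b,\cdot)$ integrates the fields in $\fa_\C$, so $C-\Im w\subset D_{\iota(b,w)}$. Conversely, if $u\in D_{R_wx}$, then for large $j$ the vector $u$ lies in
$$D_{T_wh_jx}=j^{-1}g_jD_x-\Im w.$$
Hence $u+\Im w\in\bar C$. By openness, the inclusion $D_{x'}\subset C-\Im w$ holds for all $x'\in\overline{R_w(X)}$.
\end{proof}

In particular, $s\mapsto\iota(b,isv)$ is a ray, so Lemma \ref{ray} applies to it. The next statement is the main use of cocompactness.

\begin{prop}\label{cover}
$X=H\cdot\iota(B\times iC)$.
\end{prop}
\begin{proof}
Fix $x\in X$ and $b_0\in B$. There is a constant $c_0$ such that for every $\ep>0$ some $k_\ep\in H$ moves $x_\ep$ to within $c_0$ of $\iota(b_0,i\ep v)$. By Lemma \ref{ray} and uniformity, the maps $\rho(k_\ep)^{\pm1}$ are bounded. Put $b_\ep=\pi(k_\ep x_\ep)$. Then $d(b_\ep,b_0)\leq c_0$. The two points
$$e_\ep=\iota(b_\ep,i\ep v),\qquad e_\ep'=k_\ep x_\ep$$
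lie in the same fibre of $\pi$, and $d(e_\ep,e'_\ep)\leq2c_0$ by Proposition \ref{base}(2).

We claim that $d(T_{iv}e_\ep,T_{iv}e'_\ep)\to0$ along a sequence $\ep\to0$. Choose $l_\ep\in H$ with $l_\ep e_\ep\in K$. By Lemma \ref{ray}, the maps $(\ep\rho(l_\ep))^{\pm1}$ are bounded. So we may assume that $\ep\rho(l_\ep)v$ converges in $C$, and that $l_\ep e_\ep\to e$ and $l_\ep e'_\ep\to e'$. Then $\pi(e)=\pi(e')$. For each $u\in C$, eventually $\rho(l_\ep)v-u\in C$, and therefore
$$\limsup d(T_{iv}e_\ep,T_{iv}e'_\ep)=\limsup d(T_{i\rho(l_\ep)v}l_\ep e_\ep,T_{i\rho(l_\ep)v}l_\ep e'_\ep)\leq d(T_{iu}e,T_{iu}e').$$
The infimum of the right side is $d_\infty(e,e')=0$, which proves the claim.

We may also assume that $b_\ep\to b$ and $\rho(k_\ep)^{-1}v\to v'\in C$. Then $T_{iv}e_\ep\to\iota(b,iv)$. On the other hand,
$$k_\ep^{-1}T_{iv}e'_\ep=T_{i\rho(k_\ep)^{-1}v}x_\ep\to T_{i(u_x+v')}x.$$
Since the action is proper, a subsequence of $k_\ep$ converges to an element of $H$ that maps $T_{i(u_x+v')}x$ to $\iota(b,iv)$. It maps the tube through $x$ onto $\iota(b,\cT)=\exp(\fa)\,\iota(b,iC)$.
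\end{proof}

Thus every $D_x$ is a translate of $C$, and we can define $y:X\to C$ by $D_x=C-y(x)$. It satisfies
\begin{equation}\label{yfun}
y(hx)=\rho(h)y(x),\qquad y(T_wx)=y(x)+\Im w,\qquad y(\iota(b,w))=\Im w.
\end{equation}

\begin{prop}\label{group}
There is a closed, simply connected, nilpotent normal subgroup $\cN\subset H$, containing $\exp\fa$ in its center, such that
$$\Theta:\cN\times B\times C\to X,\qquad\Theta(n,b,u)=n\,\iota(b,iu)$$
is a diffeomorphism with $\pi\circ\Theta=b$ and $y\circ\Theta=u$. Moreover, $H$ is not unimodular.
\end{prop}
\begin{proof}
Put $v_j=(j-1)v$, so that $o_j=T_{iv_j}o_1$. For $k\in H$ we have $ko_j=T_{i\rho(k)v_j}ko_1$. This has two consequences. First, $d(ko_j,o_j)$ is bounded in $j$, because the homotheties of $\cT$ are isometries. So the sequence $h_jkh_j^{-1}$ is relatively compact in $H$. Second, differentiating in $k$ gives
$$Y(o_j)=dT_{iv_j}(Y(o_1))+i\,(d\rho(Y)v_j)(o_j),\qquad Y\in\fh.$$
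By Lemma \ref{ray}, the linear maps $Y\mapsto Y(o_j)$ on $\fh$ are thus uniformly bounded.

Suppose that $\Ad(h_j)$ is unbounded on $\fh$. Then, along a subsequence, there are $Y_j\to0$ with $\Ad(h_j)Y_j\to Y\neq0$. The field $Y$ vanishes at $\lim h_jo_j$, so $\ad Y$ is semisimple on $\fh$. Its eigenvalues are limits of those of $\ad Y_j$, so they are zero. Hence $Y$ lies in the center of $\fh$, which contradicts Lemma \ref{free}.

We may therefore assume that $\Ad(h_j)\to\alpha$, an endomorphism of the Lie algebra $\fh$. Let $\fn=\ker\alpha$. It contains $\fa$, so $\det\Ad(h_j)\to0$ and $H$ is not unimodular. It is $H$--invariant, because the sequences $h_jkh_j^{-1}$ are relatively compact. For $Y\in\fn$, the conjugates $\Ad(h_j)Y$ tend to $0$. So $\ad Y$ is nilpotent, and $g_j\,d\rho(Y)\,g_j^{-1}\to0$ gives $[Y,\fa]=0$. By Engel's theorem and Lemma \ref{free}, $\cN=\exp\fn$ is closed, simply connected and nilpotent, and it acts freely.

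For $Y\in\fh$, put $k=\exp Y$ and $k'=\exp\alpha(Y)=\lim h_jkh_j^{-1}$. The definition of $R_w$ gives
$$k'R_w=R_{\rho(k')w}\,k.$$
For $Y\in\fn$ this reads $R_wk=R_w$, so $\cN$ preserves $\pi$. It also preserves $y$ by \eqref{yfun}. For general $Y$ it gives $k'\iota(b,w)=\iota(\pi(k'b),\rho(k')w)$, so the fields in $\alpha(\fh)$ are tangent to $\iota(B\times iC)$. Hence the map
$$H\times B\times C\to X,\qquad(k,b,u)\mapsto k\,\iota(b,iu)$$
has rank at most $\dim\fn+\dim_\R B+m$ everywhere. It is surjective by Proposition \ref{cover}, so Sard's theorem gives
\begin{equation}\label{dim}
\dim\fn+\dim_\R B+m\geq\dim_\R X.
\end{equation}

The map $\Theta$ is injective, since $\cN$ acts freely and preserves $\pi$ and $y$. It is an immersion. Indeed, applying $d\pi$ reduces this to the case where $Y+iu$ vanishes at a point $x$, with $Y\in\fn$ and $u\in\fa$. The two fields commute, so $\exp(sY)x=T_{-isu}x$ for small $s$. Applying $y$ gives $u=0$, and then $Y=0$. By \eqref{dim}, $\Theta$ is an open embedding.

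Finally, suppose that $\Theta(n_j,b_j,u_j)$ converges in $X$. Then $b_j$ converges. By \eqref{compare}, the sets $(C-u_j)\cap(u_j-C)$ are uniformly bounded and contain a fixed ball, so $u_j$ stays in a compact subset of $C$. By properness, $n_j$ is bounded. So the image of $\Theta$ is closed and equals $X$.
\end{proof}

\section{The classification in the general case}\label{KapMain}

It remains to recognize the complex structure in the coordinates $\Theta$.

\begin{prop}\label{ident}
There is a cocompact Siegel datum with base $B$ and cone $C$, and a biholomorphism $X\cong\cS$ that identifies $\cN$ with $\cN_F$ and $\fa$ with the real translations in $w$. Either $r=0$ or the values $F(z,z)$ span $\R^m$, and $t_{b_0}=0$ for some $b_0\in B$.
\end{prop}
\begin{proof}
The tangent space at $x$ of the fibre of $\pi$ is $\fn(x)\oplus i\fa(x)$. Hence
$$V_x=\{Y\in\fn:\ iY(x)\in\fn(x)\}$$
is a complement of $\fa$ in $\fn$, with the complex structure $J_x$ given by $(J_xY)(x)=iY(x)$. The function $y$ is smooth by Proposition \ref{group}. For $Y,Y'\in\fn$, define the Hermitian form
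$$L_x(Y,Y')=-\sum_{j,k}\frac{\partial^2y}{\partial x_j\,\partial\bar x_k}\,Y^j(x)\overline{Y'^k(x)}\in\fa_\C.$$
The objects $V_x,J_x,L_x$ are $H$--equivariant. By \eqref{yfun} they are constant along tubes, and $\fa$ lies in the kernel of $L_x$.

\emph{The form $L$ is positive.} Let $f$ be a holomorphic disc and let $\tilde y$ be the harmonic extension of $y\circ f|_{\partial\Delta}$. Lemma \ref{disc}, applied to $u=\delta-\tilde y$ with $\delta\in C$ arbitrary, shows that $y(f(0))-\tilde y(0)\in\bar C$. Therefore $L_x(Y,Y)\in\bar C$.

The orbit $\cN x$ is a level set of $y$ in a fibre of $\pi$. It is a homogeneous CR manifold with complex tangent space $V_x$ and Levi form $L_x$. If $L_x(Y,Y)=0$ for some $0\neq Y\in V_x$, then $Y$ is in the Levi kernel by semidefiniteness. The leaf of the Levi kernel through $x$ is then a complex submanifold of positive dimension and an orbit of a connected subgroup of $\cN$. Take a nonzero central element $Z$ in the Lie algebra of this nilpotent subgroup. Both $Z$ and $iZ$ are invariant vector fields on the leaf, so they are complete there and give an entire curve. Thus $L_x(Y,Y)\in\bar C\setminus\{0\}$ for all $Y\in\fn\setminus\fa$.

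\emph{The algebra $\fn$ is two--step.} The functions $\nu_x(Y)=\|L_x(Y,Y)\|_x^{1/2}$ on $\fn/\fa$ are continuous, equivariant, homogeneous and positive. By Lemma \ref{ray}, at $x=\iota(b,isv)$ with $b$ fixed,
\begin{equation}\label{scale}
\|\cdot\|_x\asymp s^{-1}\|\cdot\|,\qquad\nu_x\asymp s^{-1/2}\nu_{\iota(b,iv)}.
\end{equation}
Uniformity gives $\nu_x([Y,Y'])\leq c\,\nu_x(Y)\nu_x(Y')$. Letting $s\to\infty$, we obtain $[\fn,\fn]\subset\fa$.

\emph{The complement is constant along $\iota$.} For $x=\iota(b,isv)$ and $x'=\iota(b',isv)$, the complements $V_x$ and $V_{x'}$ differ by a linear map $\lambda:\fn/\fa\to\fa$ that is independent of $s$. The distance $d(x,x')=d(b,b')$ is also independent of $s$, so uniformity gives $\|\lambda Y\|_x\leq c\,\nu_x(Y)$. Letting $s\to0$ in \eqref{scale}, we obtain $\lambda=0$. We write $V=V_{\iota(b,w)}$ and $J_b=J_{\iota(b,w)}$.

\emph{The datum.} Let vector fields act as derivations of type $(1,0)$. Differentiating the identities $\Re(Yy)=0$, $Y\in\fn$, gives $[Y,Y']y=2i\Im L_x(Y,Y')$. Since $uy=u/2i$ for $u\in\fa$, we obtain
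\begin{equation}\label{br}
[Y,Y']=-4\Im L_x(Y,Y').
\end{equation}
Fix $b_0\in B$, identify $(V,J_{b_0})$ with $\C^r$, and let $F=L_{\iota(b_0,iv)}$. The space
$$\fq_b=\{Y+iJ_bY:Y\in V\}\subset V_\C$$
is the kernel of the evaluation of $\fn_\C$ at $\iota(b,iv)$. So it depends holomorphically on $b$ and is a subalgebra. It is abelian, because $[\fq_b,\fq_b]\subset\fa_\C\cap V_\C=0$. For $0\neq q=Y+iJ_bY$, equation \eqref{br} gives
\begin{equation}\label{pos}
\tfrac1{2i}[\bar q,q]=[Y,J_bY]\in\bar C\setminus\{0\}.
\end{equation}
The opposite sign holds on $\bar\fq_{b_0}$, so $\fq_b\cap\bar\fq_{b_0}=0$. Write $p\in V$ as $p^++p^-$ with $p^+\in\bar\fq_{b_0}$ and $p^-\in\fq_{b_0}$. Then
$$\fq_b=\{p^--(t_bp)^+:\ p\in\C^r\}$$
for antilinear maps $t_b$ that are holomorphic in $b$, and $J_b=(1+t_b)^{-1}i(1+t_b)$. By \eqref{br}, $[p^+,p'^-]=2iF(p,p')$. Hence the commutativity of $\fq_b$ and \eqref{pos} are exactly the two conditions in Definition \ref{datum}(4).

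By \eqref{modelbr} and \eqref{br}, $\cN\cong\cN_F$. The map $n\,\iota(b,iu)\mapsto n\cdot(b,0,iu)$ is then an equivariant diffeomorphism $X\to\cS$. It sends $\iota(b,w)$ to $(b,0,w)$ and respects the structures $J_b$. So its differential is complex linear along $\iota$, and by equivariance it is biholomorphic.

The span of the values $F(z,z)$ is the $H$--invariant subspace $[\fn,\fn]$, so it is $0$ or $\fa$. Since $\cN$ acts trivially on $\fn/\fa\cong V$, the complex structure induced there by $J_x$ depends only on $\pi(x)$. Thus every $h\in H$ induces a symmetry of the datum through its actions on $B$, $\fa$ and $\fn/\fa$. The map $(\pi,y):X\to B\times C$ is equivariant and surjective, so the datum is cocompact.
\end{proof}

\begin{thm}\label{main}
Let $X$ be a connected hyperbolic complex manifold. The following are equivalent:
\begin{enumerate}
\item $\Aut(X)$ is cocompact and nondiscrete,
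\item $X$ is biholomorphic to the Siegel domain of a cocompact Siegel datum.
\end{enumerate}
In this case, the base $B$ is a holomorphic retract of $X$ of smaller dimension, and $\Aut(B)$ is cocompact. The datum can be chosen to have the additional properties stated in Proposition \ref{ident}.
\end{thm}
\begin{proof}
Lemma \ref{converse} shows that (2) implies (1). For the converse, by Proposition \ref{ident} it suffices to find a pair $(H,\fa)$ as in Section \ref{KapCone}.

If $\fg$ is not semisimple, take $H=G$ and let $\fa$ be a minimal nonzero $G$--invariant subspace of the last nonzero term in the derived series of the radical.

If $\fg$ is semisimple, let $\fs$ be a simple ideal. It is normalized by a subgroup of finite index in $G$. It is noncompact, since otherwise its fields would have bounded length. Let $H$ be the normalizer in $G$ of a minimal parabolic subalgebra of $\fs$. Then $G/H$ is compact, so $H$ is cocompact. Let $\fa$ be a minimal nonzero $H$--invariant subspace of the highest restricted root space.
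\end{proof}

Induction on the dimension and Lemma \ref{converse} give the following.

\begin{cor}\label{tower}
Let $X$ be a connected hyperbolic manifold with cocompact automorphism group. Then there are holomorphic retractions $X=X_0\to X_1\to\dots\to X_l$ such that each $X_j$, $j<l$, is the Siegel domain of a cocompact datum over $X_{j+1}$, and $\Aut(X_l)$ is discrete and cocompact. In particular, $X$ is diffeomorphic to the product of $X_l$ with a Euclidean space, and biholomorphic to a domain in the product of $X_l$ with a bounded domain.
\end{cor}

\section{The classification in the unimodular case}\label{KapUni}

In this section we single out the symmetric domains among the above models.

\begin{thm}\label{split}
Let $X$ be a connected hyperbolic manifold whose automorphism group is cocompact and unimodular. Then $X\cong\Omega\times X'$, where $\Omega$ is a bounded symmetric domain and $\Aut(X')$ is discrete. Either factor may be a point.
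\end{thm}
\begin{proof}
Assume $\fg\neq0$. If $\fg$ were not semisimple, then we could take $H=G$, contrary to the last claim of Proposition \ref{group}. So $\fg$ is semisimple. Let $\fs$ be a simple ideal and $S\subset G$ the corresponding closed connected subgroup. Choose $(H,\fa)$ for $\fs$ as in the proof of Theorem \ref{main}. The group $H$ acts on $\fa$ by similarities of an inner product, so it preserves a half--line in $C$. By irreducibility, $m=1$. Thus $X=\cS$ with $C=\R_+$, and $\fg$ contains
$$e=\partial_w\in\fs,\qquad E=z\partial_z+2w\partial_w.$$

Since $[E,e]=-2e$, the map $\ad e$ is nilpotent. So all fields in $\fg$ are polynomial in $w$, with coefficients entire in $z$. Expanding them in $z$, we obtain the eigenspace decomposition $\fg=\bigoplus_{l\geq-2}\fg_l$ for $\ad E$. A field in $\fg_{-2}$ has the form $c(b)\partial_w$, and completeness forces $c$ to be real. Hence $\fg_{-2}=\R e$. Duality under the Killing form $\langle\,,\rangle$ gives $\dim\fg_2=1$ and $\fg_l=0$ for $l>2$.

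Let $x=(b,0,i)$. The values of $\fg_{\pm1}$ at $x$ lie in the $z$--directions. A nonzero nilpotent element of $\fg$ vanishes nowhere, because isotropy groups are compact. Therefore $\fg_{-1}=V$ and $\fg_1(x)\subset\fg_{-1}(x)$.

For $Y\in\fg_0$, write $[Y,e]=\chi(Y)e$. Then $Y$ acts on $V$ conformally symplectically with trace $r\chi(Y)$, so $\langle E,Y\rangle=-2(r+2)\chi(Y)$. For $f\in\fg_2$ we have $\langle[e,f],Y\rangle=\chi(Y)\langle e,f\rangle$. So we can choose $f$ with $[e,f]=E$. In particular, $E$ and all $\fg_l$ with $l\neq0$ lie in $\fs$. Moreover, $f-w^2\partial_w-wz\partial_z$ is independent of $w$ and has weight $2$, so it vanishes for $z=0$. Hence $(e+f)(x)=0$.

Let $\fk_x\subset\fs$ be the isotropy algebra of $x$, and $K_x$ its compact connected group. We have shown that $\fs=\fk_x+(\fs\cap\fg_{\leq0})$, where the second summand normalizes $\R e$. So $K_x$ has an open orbit in the connected manifold $\Ad(S)\R e$, and is thus transitive on it. Consequently the vectors $\Ad(k)e$, $k\in K_x$, span $\fs$. Since $ie(x)=\frac12E(x)$, the space $\fs(x)$ is complex.

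Choose a Cartan involution $\theta$ of $\fs$ whose fixed algebra $\fk$ contains $\fk_x$. It commutes with $\ad(e+f)$. So it preserves the plane spanned by $E$ and $e-f$, which corresponds to the eigenvalues $\pm2i$. The Killing form is positive definite on this plane, so $\theta=-1$ there and $\theta e=f$. If $Y\in\fk$ is orthogonal to $\fk_x$, then
$$0=\langle Y,\Ad(k)(e+\theta e)\rangle=2\langle Y,\Ad(k)e\rangle\qquad\text{for all }k\in K_x,$$
so $Y=0$. Hence $\fk_x=\fk$.

Every $S$--orbit contains a point $(b,0,i)$, and $\fs$ was arbitrary. Thus all orbits of the identity component $G^0$ are complex, and all isotropy groups are conjugates of a maximal compact subgroup $U$. The fixed set $X'$ of $U$ is a complex submanifold that meets each orbit exactly once, and transversally by the slice theorem. So $G^0/U\times X'\to X$ is a diffeomorphism, and $X'$ is connected. There are only finitely many invariant complex structures on $G^0/U$, so all orbits induce the same one. With this structure $\Omega=G^0/U$ is a bounded symmetric domain, and the diffeomorphism is holomorphic. A complete holomorphic vector field on $X'$ gives a central element of $\fg$, so $\Aut(X')$ is discrete.
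\end{proof}

Theorems \ref{main} and \ref{split} also reprove Nakajima's theorem that a homogeneous hyperbolic manifold is a bounded domain. Indeed, if $\fg$ is semisimple, then $G$ is unimodular and $X=\Omega$. Otherwise $H=G$ is transitive on $B$, and Lemma \ref{converse} allows an induction.

\begin{cor}\label{simple}
Let $\cS$ be the Siegel domain of a cocompact datum whose edge is 2--nondegenerate at some point. If $\Aut(\cS)$ is unimodular, for instance if $\cS$ is a Galois cover of a compact manifold, then $\cS$ is a bounded symmetric domain.
\end{cor}
\begin{proof}
Write $\cS=\Omega\times X'$ as in Theorem \ref{split}. The Lie algebra $\fn$ of $\cN_F$ consists of fields on $\Omega$. The structure $J_b$ is determined by the complex linear relations among their values at a point over $b$, so it is constant along $X'$. The tangent spaces of the fibres over $B$ are spanned by $\fn_\C$, so $TX'$ injects into $TB$ at every point. Its image lies in $\ker dJ$. By Proposition \ref{edge}, $X'$ is a point.
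\end{proof}

Unimodularity cannot be omitted, and the Appendix gives the smallest examples. In higher dimensions, let a compact complex manifold be immersed in a torsion--free arithmetic quotient of the Siegel upper half--space of genus $r$. Its universal cover, with the lifted immersion as period map, gives a cocompact datum with $m=1$ and an everywhere 2--nondegenerate edge.

\appendix

\section{Manifolds of dimension two and three}

Here we spell out Theorem \ref{main} in the lowest dimensions.

\begin{prop}
Let $X$ be a connected hyperbolic manifold whose automorphism group is cocompact and nondiscrete. If $\dim X=2$, then $X$ is the ball or the product of $\Delta$ with a Riemann surface. If $\dim X=3$, then $X$ is one of the following:
\begin{enumerate}
\item the ball,
\item the product of $\Delta$ with a complex surface,
\item the tube over a three--dimensional convex cone with cocompact linear automorphism group,
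\item the domain
$$\Bigl\{(b,z,w)\in B\times\C^2:\ \Im w>\frac{|z|^2-\Re(\overline{\tau(b)}z^2)}{1-|\tau(b)|^2}\Bigr\},$$
where $B$ is a hyperbolic Riemann surface and $\tau:B\to\Delta$ is a holomorphic map that is equivariant for a cocompact group of automorphisms of $B$.
\end{enumerate}
\end{prop}
\begin{proof}
We have $\dim X=\dim B+r+m$ with $m\geq1$. If $r=0$, then $X$ is the product of $B$ with the tube over $C$, which is $\Delta^m$ for $m\leq2$. If $r\geq1$, then the spanning property gives $m\leq r^2$, and so $m=1$. If $B$ is a point, we obtain the ball. The remaining case is $\dim B=r=m=1$, where $F(z,z)=|z|^2$ and $t_bz=\tau(b)\bar z$. A symmetry acts on the values of $\tau$ by an automorphism of $\Delta$.
\end{proof}

In case (4), the edge is 2--nondegenerate where $\tau'\neq0$. At such points $\tau$ is a local coordinate, so the edge is locally the five--dimensional simple model with $\fg=\mathfrak{sp}(4,\R)$, and both of its fundamental invariants \cite{Gr20} vanish.

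Nevertheless, the domain need not be homogeneous. Let $\tau:\Delta\to\Delta$ be the lift of a ramified covering between compact Riemann surfaces of genus at least two. The datum is cocompact, and $\cS$ is biholomorphic to a bounded domain in $\C^3$. If $\cS$ were homogeneous, it would be symmetric by \'E. Cartan's classification in $\C^3$. In the grading from the proof of Theorem \ref{split}, the fields in $\fg_l$, $l\neq0$, are tangent to the fibres along $z=0$, so $\fg_0$ would be transitive on $B$. Since $\fg_0$ normalizes $\fn$, the rank of $d\tau$ would be constant, which is false. So $\cS$ has a cocompact automorphism group, is not homogeneous, and by Corollary \ref{simple} is not a Galois cover of any compact manifold.

\end{document}
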